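\documentclass[12pt,reqno]{article}
\usepackage{a4wide,amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\vt}{\vartheta}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Kinetic limit and failure of Fourier's law for a disordered harmonic
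crystal with thermostatted boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an unpinned harmonic crystal with independent random masses, in
dimension $d=2$ or $3$, with Langevin thermostats on two opposite faces of a cube
of side $N$. The bulk dynamics is Hamiltonian and the strength of the disorder is
fixed. In the stationary state, the energy of the phonons with frequencies of
order $N^{-1/(d+1)}$ converges almost surely to the solution of a linear kinetic
equation, with Rayleigh scattering in the bulk and reflection-absorption at the
thermostats. As a consequence, Fourier's law fails. The conductivity is at least
$(\kappa_*+o(1))N^{1/(d+1)}$, with the predicted exponent and a constant given by
the kinetic equation.
\end{abstract}

\section{Introduction}

We consider a harmonic crystal with random masses, in dimension $d=2$ or $d=3$,
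placed between two thermostats. The atoms are labelled by
$x\in\Lambda=\{1,\ldots,N\}^d$, with periodic boundary conditions in
$x_2,\ldots,x_d$. The faces $\Gamma_0=\{x_1=1\}$ and $\Gamma_1=\{x_1=N\}$ are free.
The displacements $\mathfrak q_x$ and the velocities $\mathfrak v_x$ satisfy
\begin{equation}\label{dyn}
\begin{aligned}
&d\mathfrak q_x=\mathfrak v_x\,dt,\\
&m_x\,d\mathfrak v_x=(\Delta\mathfrak q)_x\,dt+\sum_{j=0,1}1_{\Gamma_j}(x)
\Big(-\ga\mathfrak v_x\,dt+\sqrt{2\ga T_j}\,dB_x\Big).
\end{aligned}
\end{equation}
Here, $\Delta$ is the graph Laplacian of $\Lambda$, the $B_x$ are independent
Brownian motions, $\ga>0$, and $T_0\neq T_1$ are the temperatures. We assume that
the masses are independent and identically distributed, with
\begin{equation}\label{mass}
m_x=1+\xi_x,\qquad \bbE\xi_x=0,\qquad \bbE\xi_x^2=\sigma^2>0,\qquad
0<m_-\le m_x\le m_+<+\infty .
\end{equation}
Their law does not depend on $N$ and need not have a density. A mixture of two
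isotopes is the basic example.

For each realization of the masses, the velocities and the relative displacements
have a unique stationary state. We denote by $\cE_N(x,\om)$ the power spectrum of
$\mathfrak v_x$ in this state, so that its autocorrelation is
$\int_0^\infty\cos(\om t)\cE_N(x,\om)d\om$. The heat current $J_N$ and the
conductivity $\kappa_N$ are
\begin{equation}\label{landauer}
J_N=\frac{T_0-T_1}{2\pi}\int_0^{\infty}\cT_N(\om)\,d\om,\qquad
\kappa_N=\frac{J_N}{N^{d-2}(T_0-T_1)},
\end{equation}
where $\cT_N\ge0$ is the transmission function, given by \eqref{ET} below.
Fourier's law would mean that $\kappa_N$ has a finite positive limit.

When the masses are equal, the phonons do not scatter and $\kappa_N$ is of
order $N$, see \cite{RLL,Nak}. With random masses and $d=1$, the problem goes back
to \cite{CL,RG}. The averaged conductivity is of order $N^{1/2}$ for the
free-end model of \cite{RG}, see \cite{Ver}, and of order $N^{-1/2}$ for fixed
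ends, see~\cite{AH}. In higher dimensions, the Rayleigh formula suggests that a
phonon of a low frequency $\om$ scatters at a rate of order $\om^{d+1}$. This
degeneracy leads to the prediction $\kappa_N\sim N^{1/(d+1)}$ for free faces,
which is discussed and tested numerically in~\cite{CKRDLS}. To our knowledge, it
has not been proved that $\kappa_N$ is unbounded for $d\ge2$.

Our aim is to describe the phonons responsible for this effect. Their mean free
path is comparable to $N$, so their frequencies are
\[
\om=\eps s,\qquad \eps:=N^{-1/(d+1)},\qquad s>0 .
\]
Let $y\in[0,1]$ stand for $x_1/N$, and $\mu\in[-1,1]$ for the first component of the
direction of propagation. We write $\langle F\rangle$ for the average of $F(\mu)$
over the unit sphere $S^{d-1}$, and set
\[
C_d:=\frac{|S^{d-1}|}{(2\pi)^d},\qquad c_d:=\frac\pi2C_d,\qquad
R(s):=c_d\sigma^2s^{d+1}.
\]
The limiting energy density $W(s,y,\mu)$ is the unique bounded solution of the
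stationary phonon Boltzmann equation
\begin{equation}\label{kin}
\mu\,\partial_yW=R(s)\big(\langle W\rangle-W\big),\qquad 0<y<1,
\end{equation}
with the boundary conditions
\begin{equation}\label{bc}
\begin{aligned}
W(s,0,\mu)&=p(\mu)W(s,0,-\mu)+\fg(\mu)T_0,\\
W(s,1,-\mu)&=p(\mu)W(s,1,\mu)+\fg(\mu)T_1,
\end{aligned}
\qquad 0<\mu\le1 .
\end{equation}
The probabilities of reflection and absorption at a thermostat are
\[
p(\mu)=\Big(\frac{\mu-\ga}{\mu+\ga}\Big)^2,\qquad
\fg(\mu)=1-p(\mu)=\frac{4\ga\mu}{(\mu+\ga)^2}.
\]
The flux $\langle\mu W\rangle$ does not depend on $y$, and we write it as
$(T_0-T_1)\,j(s)$. The following is the main result.

\begin{thm}\label{main}
Let $d\in\{2,3\}$ and assume \eqref{mass}. The following holds for almost every
realization of the masses. For any $\varphi\in C_c^\infty(0,+\infty)$, and any
sites $x^N\in\Lambda$ with $x^N_1/N\to y\in(0,1)$, we have
\begin{align}
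\lim_{N\to+\infty}\frac1{\eps^{d}}\int_0^\infty\varphi\Big(\frac\om\eps\Big)
\cE_N(x^N,\om)\,d\om
&=C_d\int_0^\infty\varphi(s)\,\langle W(s,y,\cdot)\rangle\,s^{d-1}ds,\label{convE}\\
\lim_{N\to+\infty}\frac1{2\pi\eps^{d}N^{d-1}}\int_0^\infty
\varphi\Big(\frac\om\eps\Big)\cT_N(\om)\,d\om
&=C_d\int_0^\infty\varphi(s)\,j(s)\,s^{d-1}ds.\label{convT}
\end{align}
\end{thm}

This has the following consequence for the conductivity.

\begin{thm}\label{fourier}
Under the same assumptions, almost surely,
\begin{equation}\label{kstar}
\liminf_{N\to+\infty}\frac{\kappa_N}{N^{1/(d+1)}}\ge
\kappa_*:=C_d\int_0^\infty j(s)s^{d-1}ds\in(0,+\infty).
\end{equation}
Moreover, if $\kappa_N^A$ is the contribution to $\kappa_N$ of the frequencies
$\eps/A\le\om\le A\eps$, then, almost surely,
\[
\lim_{A\to+\infty}\lim_{N\to+\infty}N^{-1/(d+1)}\kappa_N^A=\kappa_*.
\]
\end{thm}

We expect that $N^{-1/(d+1)}\kappa_N$ itself converges to $\kappa_*$, but we do not
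prove the matching upper bound. Its main ingredient would be an Ohm's law bound on
the transmission at the frequencies $\om\gg\eps$, for which the crystal is many
mean free paths long.

Let us outline the proof. We first move the frequency to $z=\om+ia/N$, which amounts
to a weak uniform damping. We then connect the crystal to a deterministic absorbing
medium by uncovering the masses one at a time, in a random order. A site that is
still covered carries a complex self-energy and also a heat source, whose strength
solves a discrete version of \eqref{kin}. With this choice, the Green's function
and the energy density are nearly martingales. When $a$ is a large constant, their
fluctuations grow by at most a small power of $N$, and dispersion makes up for this
loss. No diagrammatic expansion is needed. Finally, an analytic continuation in $a$
and an energy identity take us back to the real frequencies.

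Kinetic equations with conditions of the type \eqref{bc}, and with a scattering rate
that vanishes for long waves, were studied in one dimension by Komorowski, Olla and
Ryzhik \cite{KOR}, who obtained a fractional diffusion limit. The conditions at a
thermostat were derived from an ordered chain in \cite{KORS}, and bulk scattering
was added in \cite{KO20}, by means of a conservative noise as in \cite{BOS}. For a
noisy chain between two thermostats, the fractional limit has recently been obtained
directly from the microscopic dynamics \cite{KO25,KO26}. In these microscopic
models, the bulk scattering is caused by the noise. Here, it is produced by the
Hamiltonian dynamics. It preserves the frequency, so no fractional Laplacian
appears, but the anomalous conduction is again due to the degeneracy of the rate.

Linear kinetic equations have been derived from wave dynamics in a random medium
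in \cite{S77,EY} and, for crystals with random masses, in \cite{LS}. These results
concern the initial value problem in the whole space, with weak disorder. Formal
derivations for general waves are in \cite{RPK}. We do not know of an earlier
derivation of a stationary boundary value problem such as \eqref{kin}--\eqref{bc}.
The idea of following a resolvent along a stochastic flow, with a compensating
self-energy, comes from random matrix theory, see \cite{vSW,YY}. The use of
dispersion and concentration in place of diagrams is close in spirit to the work
\cite{BDH} on the Anderson model. The auxiliary heat sources are reminiscent of the
self-consistent reservoirs of \cite{BRV}.

\section{Some preliminaries}

\subsubsection*{The stationary state and the Green's function}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm in
$\ell^2(\Lambda)$, and $e_x$ for the standard basis. Functions on $\Lambda$ are
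identified with diagonal matrices. Let $\Pi_j=1_{\Gamma_j}$ and $\Pi=\Pi_0+\Pi_1$.
For $\im z>0$, define the complex symmetric matrices
\[
G(z)=(-\Delta-z^2m-i\ga z\Pi)^{-1},\qquad H(z)=zG(z),
\]
and set $\phi_j(x,z)=\ga\|\Pi_jH(z)e_x\|^2$. Pairing the equation for $Ge_x$ with
$zGe_x$ and with $Ge_x$, we obtain
\begin{align}
&\im H_{xx}=\phi_0(x,z)+\phi_1(x,z)+\im z\,\big(Ge_x,(-\Delta+|z|^2m)Ge_x\big),
\label{energy}\\
&(Ge_x,-\Delta Ge_x)\le|G_{xx}|+m_+|z|^2\|Ge_x\|^2.\label{grad}
\end{align}
The rational function $H$ has no poles in the closed upper half-plane. Indeed, the
same pairing shows that there is no null vector for $\im z>0$, and that a null
vector at a real $z\ne0$ vanishes on the faces. The equation then makes it vanish
layer by layer. At $z=0$, the kernel of $\Delta$ consists of the constants, on which
$\Pi$ is positive, so that $G$ has a simple pole.

Thus, \eqref{dyn} is exponentially stable modulo translations, and $-iH$ is the
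response of the velocities to an applied force. Since $H\sim-(zm)^{-1}$ at infinity,
\begin{equation}\label{sumrule}
\frac2\pi\int_0^\infty\big(\phi_0(x,\om)+\phi_1(x,\om)\big)d\om=\frac1{m_x}.
\end{equation}
The current $J_N$ is the stationary average of
$\ga\sum_{x\in\Gamma_1}(\mathfrak v_x^2-T_1/m_x)$. This gives \eqref{landauer}, with
\begin{equation}\label{ET}
\cE_N(x,\om)=\frac2\pi\sum_{j=0,1}T_j\phi_j(x,\om),\qquad
\cT_N(z)=4\ga\sum_{x\in\Gamma_1}\phi_0(x,z).
\end{equation}
These formulas are classical, see \cite{CL,CKRDLS}.

Let $\cP$ denote the Poisson extension from the real axis to the upper half-plane.
The functions $\phi_j(x,\cdot)$ are bounded and subharmonic, and
$\cP\phi_0+\cP\phi_1=\im H_{xx}$. Hence,
\begin{equation}\label{sand1}
0\le\cP\phi_j(x,z)-\phi_j(x,z)\le\im H_{xx}(z)-\phi_0(x,z)-\phi_1(x,z).
\end{equation}
We sum this over $\Gamma_1$ and use \eqref{energy}--\eqref{grad}. By the symmetry
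of $G$, we have
$\ga|z|^2\sum_{x\in\Gamma_1}\|Ge_x\|^2=\sum_w\phi_1(w,z)\le\im\tr H$. It follows that
\begin{equation}\label{sand2}
0\le\cP\cT_N(z)-\cT_N(z)\le C\im z\,\Big(N^{d-1}\max_x|G_{xx}(z)|+\im\tr H(z)\Big).
\end{equation}

\subsubsection*{A probabilistic representation for the kinetic equation}

Fix $s>0$ and let $R=R(s)$. For $a\ge0$, set $\alpha=R+2a$ and consider the damped
equation $\mu\partial_yW_a=R\langle W_a\rangle-\alpha W_a$, with the conditions
\eqref{bc} for $T_0=1$, $T_1=0$. Let a particle start at $y$ with the velocity
$-\mu$. At the rate $R$, it picks a new direction uniformly on the sphere. At a
wall, it is absorbed with the probability $\fg(|\mu|)$, and is reflected otherwise.
After each scattering, the chance to be absorbed before the next one is bounded
below, so the absorption time $\mathfrak t$ is finite almost surely. Iterating the
Duhamel formula shows that the unique bounded solution is
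\[
W_a(y,\mu)=\bbE\big[e^{-2a\mathfrak t},\ \hbox{the particle is absorbed at }0\big].
\]
Therefore, the functions
\[
\mathsf w_a(y):=\langle W_a(y,\cdot)\rangle,\qquad
\mathsf j_a:=\langle1_{\mu>0}\,\mu\,\fg(\mu)W_a(1,\mu)\rangle
\]
are holomorphic for $\re a>0$ and continuous at $a=0$. In addition,
\begin{equation}\label{azero}
\mathsf w_0(y)+\mathsf w_0(1-y)=1,\qquad
\langle W\rangle=T_0\mathsf w_0(y)+T_1\mathsf w_0(1-y),\qquad j(s)=\mathsf j_0 .
\end{equation}
The straight paths from $y$ to $y'$, with reflections at the walls, have the lengths
$\ell$ and the numbers of reflections $\nu$ given by
\[
(\ell,\nu)=(|y-y'+2l|,\,2|l|)\quad\hbox{or}\quad
(\ell,\nu)=(|y+y'+2l|,\,|2l+1|),\qquad l\in\bbZ .
\]
Integration along these paths gives
\begin{equation}\label{peierls}
\mathsf w_a(y)=\mathsf u(y)+\int_0^1\mathsf k(y,y')\mathsf w_a(y')dy',\qquad
\mathsf j_a=\mathsf b+R\int_0^1\mathsf u(1-y)\mathsf w_a(y)dy,
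\end{equation}
where
\begin{gather*}
\mathsf k(y,y')=R\Big\langle\frac{1_{\mu>0}}\mu\sum_{(\ell,\nu)}p^\nu
e^{-\alpha\ell/\mu}\Big\rangle,\qquad
\mathsf u(y)=\Big\langle1_{\mu>0}\,\fg\,
\frac{e^{-\alpha y/\mu}+pe^{-\alpha(2-y)/\mu}}{1-p^2e^{-2\alpha/\mu}}\Big\rangle,\\
\mathsf b=\Big\langle1_{\mu>0}\,\frac{\mu\,\fg^2e^{-\alpha/\mu}}
{1-p^2e^{-2\alpha/\mu}}\Big\rangle .
\end{gather*}
As $\int_0^1\mathsf k(y,y')dy'\le R/\alpha$, the first equation in \eqref{peierls}
is solved by its Neumann series when $a>0$.

\subsubsection*{Three standard inequalities}

Freedman's inequality \cite{Fr,vdG} says that a real martingale $\mathcal M$ that
starts at zero, has jumps at most $J$ and predictable quadratic variation at most
$v$, satisfies
\begin{equation}\label{freedman}
\bbP\big[\sup_t|\mathcal M_t|\ge u\big]\le2\exp\Big(-\frac{u^2}{2v+2Ju}\Big).
\end{equation}
The Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas} says that the empirical
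distribution function of $n$ i.i.d.\ variables deviates from the true one by more
than $u$, in the uniform norm, with a probability at most $2e^{-2nu^2}$. Finally,
van der Corput's inequality \cite[Theorem 5.9]{Tit} says that if $\Phi$ is real and
$\varkappa\le|\Phi''|\le A\varkappa$ on an interval of length at most $L$, with
$L\ge1$, then the sum over the integers in this interval satisfies
\begin{equation}\label{vdc}
\Big|\sum_ne^{i\Phi(n)}\Big|\le C\big(AL\varkappa^{1/2}+\varkappa^{-1/2}\big).
\end{equation}

\section{The effective medium}\label{sec3}

We fix a compact interval $I\subset(0,+\infty)$. For $s\in I$, we set
\[
\om=\eps s,\qquad z=\om+\frac{ia}N,\qquad \eta=\im z^2=\frac{2a\om}N,\qquad
\la=\sigma^2\om^4,\qquad \rho=c_d\om^{d-2}.
\]
Note that $N\asymp\om^{-d-1}$, and
\begin{equation}\label{scales}
\frac{\la\rho N}{\om}=R(s),\qquad \frac{\la\rho}\eta=\frac{R(s)}{2a}.
\end{equation}
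In this and the next section, $a\ge a_0$, where $a_0\ge1$ is a large constant that
depends only on $I$ and on the model, and $N$ is large, depending on $a$. The
constants $c,C,C_0$ do not depend on $a$, $s$ and $N$. We write $A\lesssim B$ if
$A\le C(a)(\log N)^CB$, and we put $\delta=1/200$.

\subsection{The transverse modes}

Let $k\in(2\pi/N)\bbZ^{d-1}\cap(-\pi,\pi]^{d-1}$ be a transverse wave number, and
denote by $\cA[\,\cdot\,]=N^{1-d}\sum_k$ the average over $k$. Suppose that
\begin{equation}\label{zeta}
|\zeta-\om^2|\le\om^3,\qquad \im\zeta\ge\eta .
\end{equation}
We define $E$ and the longitudinal wave number $q$ by
\[
4\sin^2\frac q2=E:=\zeta-\sum_{l=2}^d(2-2\cos k_l),\qquad \im q>0,\quad 0<\re q<\pi.
\]
Then, $|q|\asymp|\sin q|\asymp|E|^{1/2}\ge\eta^{1/2}$ and $\re q\le C\om$. The real
and imaginary parts of $E=2-2\cos q$ give
\begin{equation}\label{imq}
\im q\ge\frac{c\eta}{|q|},\qquad \im q\ge c|q|\ \hbox{ if }\re E\le0,\qquad
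\im q\ge\frac{ca}N.
\end{equation}
For $c\eta^{1/2}\le u\le\om$, the set $\{|q|\le u\}$ lies in a shell of radius about
$\om$ and thickness $Cu^2/\om\ge c/N$. For $u\ge\om$, it lies in a ball of radius
$Cu$. Thus, $\cA[1_{|q|\le u}]\le Cu^2(\om+u)^{d-3}$, and a dyadic decomposition
yields, for $0<u\le C\om$,
\begin{equation}\label{count}
\begin{aligned}
&\cA\big[|q|^{-1}\big]\le C\log N,&&\cA\big[|q|^{-1}1_{|q|\le u}\big]\le C\om^{d-3}u,\\
&\cA\big[|q|^{-2}\big]\le C\om^{d-3}\log N,\qquad&&
\cA\big[|q|^{-3}1_{|q|\ge u}\big]\le C\om^{d-3}u^{-1}.
\end{aligned}
\end{equation}
Given $\vt\in(0,1)$, we call a mode propagating if $\re E\ge\vt^2\om^2$, evanescent
if $\re E\le-\vt^2\om^2$, and grazing otherwise. For a propagating mode, put
$\mu=(1-|k|^2/\om^2)^{1/2}$. If $\vt$ is fixed, then $q/\om=\mu+o(1)$ uniformly over
these modes. As $\om N\to+\infty$, the Riemann sums converge: for a continuous $\psi$,
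\begin{equation}\label{riemann}
\cA[1_{\rm prop}\psi(\mu)]=4\om\rho\,\big(\langle1_{\mu>\vt}\,\mu\,\psi(\mu)\rangle+o(1)\big).
\end{equation}

Consider the function
\[
h(\zeta)=\cA\Big[\frac i{2\sin q}\Big],\qquad h_0:=h(z^2).
\]
By \eqref{count}, we have $|h_0|\le C\log N$. In $\im h_0$, the propagating modes
contribute $\rho(\langle2\cdot1_{\mu>\vt}\rangle+o(1))$, and the grazing ones
$O(\vt\rho)$. The function $i/\sin q$ is real for $E<0$, and its derivative in $E$
is $O(|q|^{-3})$, so the evanescent modes contribute $O(\eta\om^{d-4}/\vt)=o(\rho)$.
Therefore,
\begin{equation}\label{imh}
\im h_0=\rho\,(1+o(1)).
\end{equation}
From now on, we take
\[
\zeta=z^2+\la h_0,\qquad M=(-\Delta-\zeta-i\ga z\Pi)^{-1}.
\]
This $\zeta$ satisfies \eqref{zeta}, and $N\im\zeta/\om=2a+R(s)+o(1)$. Also,
$|h'|\le C\om^{d-3}\eta^{-1/2}$ on the segment from $z^2$ to $\zeta$, by
\eqref{count}. As $d\le3$, this gives
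\begin{equation}\label{hh}
|h(\zeta)-h_0|\lesssim\om^{1/2}\rho .
\end{equation}

\subsection{Estimates on the Green's function}

In the mode $k$, the matrix $M$ reduces to the Green's function $M_k(n,n')$ of a
second order difference equation on $\{1,\ldots,N\}$. The condition at the left end
is $F(0)-F(1)=i\ga zF(1)$. It holds for $F(n)=e^{-iq(n-1/2)}+re^{iq(n-1/2)}$, where
\[
r=\frac{2\sin(q/2)-\ga ze^{-iq/2}}{D},\qquad D=2\sin(q/2)+\ga ze^{iq/2}.
\]
Both terms in $D$ lie in the first quadrant, so $|D|\ge c(|q|+\om)$ and $|r|\le C$.
By \eqref{imq}, we have $|r^2e^{2iqN}|\le1/2$ if $a_0$ is large. The Wronskian
formula gives, for $n\le n'$,
\begin{equation}\label{images}
M_k(n,n')=\frac{i\,e^{iqN}F(n)F(N+1-n')}{2\sin q\,(1-r^2e^{2iqN})}
=\frac i{2\sin q}\sum_{(\ell,\nu)}r^\nu e^{iq\ell},
\end{equation}
where $(\ell,\nu)$ runs over $(|n-n'+2Nl|,2|l|)$ and $(|n+n'-1+2Nl|,|2l+1|)$, with
$l\in\bbZ$. There are at most two terms for each $\nu$, and they satisfy
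$\ell\ge|n-n'|$ and $\ell\ge(\nu-1)N$. In particular,
\begin{equation}\label{Mk}
|M_k(n,n')|\le C|q|^{-1}e^{-|n-n'|\im q}.
\end{equation}
Since $F(1)=2\sin q/D$, we also have
\begin{equation}\label{Mbd}
M_k(1,n)=\frac iD\cdot\frac{e^{iq(n-1/2)}+re^{iq(2N-n+1/2)}}{1-r^2e^{2iqN}},\qquad
M_k(1,N)=\frac{2i\sin q\;e^{iqN}}{D^2(1-r^2e^{2iqN})}.
\end{equation}
The following dispersive estimate is proved in Appendix \ref{app}.

\begin{lemma}\label{osc}
For $\ell\ge\om^{-3/2}$, $\nu\ge0$ and $\mathbf x\in\bbZ^{d-1}$, we have
\begin{equation}\label{osc1}
\Big|\cA\Big[e^{ik\cdot\mathbf x}\,\frac{r^\nu e^{iq\ell}}{\sin q}\Big]\Big|
\le C^{\nu+1}\om^{1/32}\rho\,e^{-ca\ell/N}.
\end{equation}
If $\vt$ is fixed, $\psi$ is smooth, $\ell,\ell'\ge0$ are $O(N)$, and
$|\ell-\ell'|/N$ stays away from zero, then
\begin{equation}\label{osc2}
\cA\big[1_{\rm prop}\,\psi(\mu)\,e^{iq\ell}\,\overline{e^{iq\ell'}}\big]=o(\om\rho).
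\end{equation}
\end{lemma}

We call a site $x$ interior if $\om^{-3/2}\le x_1\le N-\om^{-3/2}$.

\begin{prop}\label{Mest}
For all $x,x'\in\Lambda$, we have
\begin{gather}
|M_{xx'}|\le C\log N,\qquad 0<\im M_{xx}\le C\rho\log N,\qquad
\la\|Me_x\|^2\le C_0/a,\label{M1}\\
\la\sum_w|M_{xw}|^4+\la\sum_w|M_{ww}-h_0|^2|M_{xw}|^2\le\om^{10\delta}\rho^2.\label{M2}
\end{gather}
Moreover, $\im M_{xx}=\rho(1+o(1))$, uniformly over the interior sites.
\end{prop}
\proof
The first bound in \eqref{M1} follows from \eqref{Mk} and \eqref{count}. By the
Plancherel formula in the transverse variables, so does the bound for one layer:
\begin{equation}\label{layer}
\bar Q(x_1,n):=\sum_{w:\,w_1=n}|M_{xw}|^2=\cA\big[|M_k(x_1,n)|^2\big]\le C\om^{d-3}\log N .
\end{equation}
Summing \eqref{Mk} over $n'$ first, and using \eqref{imq}, we get
\[
\|Me_x\|^2\le C\cA\Big[\frac1{|q|^2\im q}\Big]\le\frac{C\rho}\eta+C\om^{d-4}.
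\]
With \eqref{scales}, this is the third bound in \eqref{M1}. The second one follows
from the identity $\im M_{xx}=\im\zeta\,\|Me_x\|^2+\ga\om\|\Pi Me_x\|^2$.

Next, we sum \eqref{osc1} over the terms in \eqref{images}. The series converges
when $a_0$ is large. Using also \eqref{hh}, we find that
\[
|M_{xw}|\le C\om^{1/32}\rho\ \hbox{ if }|x_1-w_1|\ge\om^{-3/2},\qquad
|M_{ww}-h_0|\le C\om^{1/32}\rho\ \hbox{ if $w$ is interior}.
\]
The last claim of the proposition now follows from \eqref{imh}. The sites $w$ for
which both of these bounds apply contribute at most $C\om^{1/16}\rho^2$ to
\eqref{M2}. The other sites lie in $C\om^{-3/2}$ layers. By \eqref{layer}, their
contribution is $\lesssim\la\om^{-3/2}\om^{d-3}\le C\om^{1/2}\rho^2$.
\qed

\subsection{The discrete kinetic equation and its limit}

Let $Q$ be the matrix with the entries $|M_{xw}|^2$. For $a_0\ge2C_0$, the norm of
$\la Q$ on $\ell^\infty(\Lambda)$ is at most $1/2$. We consider the three sources
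\begin{equation}\label{sources}
\beta=\ga\om\Pi_0,\qquad \beta=\ga\om\Pi_1,\qquad \beta\equiv\eta,
\end{equation}
and denote by $f=f^\beta\ge0$ the solution of
\begin{equation}\label{feq}
f=Q(\beta+\la f).
\end{equation}
Since $Q\beta(x)\le\im M_{xx}$, we have $f\lesssim\rho$. For $\beta\equiv\eta$, the
third bound in \eqref{M1} gives
\begin{equation}\label{feta}
\la f\le2C_0\eta/a .
\end{equation}

\begin{prop}\label{flim}
Let $\beta=\ga\om\Pi_0$, and let $s=s_N$ converge in $I$. If
$x^N_1/N\to y\in(0,1)$, then $f(x^N)/\rho\to\mathsf w_a(y)$. On the face
$\Gamma_1$, we have $\ga f/\rho\to\mathsf j_a$.
\end{prop}
\proof
The function $f$ depends only on $x_1$. With $n=\lceil Ny\rceil$ and
$n'=\lceil Ny'\rceil$, set
\[
\mathsf w_N(y)=\frac{f(n)}\rho,\quad \mathsf k_N(y,y')=\la N\bar Q(n,n'),\quad
\mathsf u_N(y)=\frac{\ga\om}\rho\bar Q(n,1),\quad
\mathsf b_N=\frac{\ga^2\om}\rho\bar Q(N,1).
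\]
By \eqref{scales} and the symmetry $n\mapsto N+1-n$, equation \eqref{feq} gives the
exact analog of \eqref{peierls} for these functions, with $\ga f(N)/\rho$ in place
of $\mathsf j_a$. We need to pass to the limit in its coefficients. Let
$y_N\to y\in(0,1)$.

Fix $\vt$. Uniformly over the propagating modes, we have
\[
N\im q=\frac\alpha{2\mu}+o(1),\qquad r=\frac{\mu-\ga}{\mu+\ga}+o(1),\qquad
\frac D\om=\mu+\ga+o(1).
\]
We expand $|M_k(n,n')|^2$ by means of \eqref{images}. The double series is dominated
by a geometric one. If $y'\in(0,1)$ differs from $y$ and $1-y$, then the lengths of
distinct paths differ by order $N$, so the cross terms vanish in the limit, by
\eqref{osc2}. We evaluate the diagonal terms by \eqref{riemann}. Thus, the
propagating part of $\mathsf k_N(y_N,y')$ is bounded, and converges for a.e.\ $y'$
to the expression for $\mathsf k(y,y')$ restricted to $\mu>\vt$. By
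\eqref{imq}, \eqref{count} and \eqref{Mk}, the other modes contribute at most
$C\vt+C\la\om^{d-4}/\vt$ to the $L^1(dy')$ norm. Letting $\vt\to0$, we conclude that
\begin{equation}\label{kconv}
\mathsf k_N(y_N,\cdot)\to\mathsf k(y,\cdot)\quad\hbox{in }L^1(0,1).
\end{equation}
The same computation, starting from \eqref{Mbd}, gives
$\mathsf u_N(y_N)\to\mathsf u(y)$ and $\mathsf b_N\to\mathsf b$. Here, we use the
bound
\[
|M_k(1,n)|\le C(|q|+\om)^{-1}e^{-(n-1)\im q},
\]
which shows that the grazing modes contribute $O(\vt^2)$, and that the evanescent
ones are exponentially small. It also shows that $\mathsf u_N\le C\log N$
everywhere, and $\mathsf u_N\le C$ for $y\ge1/(\om N)$.

By \eqref{layer}, we have $\mathsf k_N\le C\log N$. The interval $y\le1/(\om N)$ is
therefore negligible in all the integrals, and $\mathsf w_N-\mathsf u_N$ is bounded.
By \eqref{kconv} and bounded convergence, each term of the Neumann series for
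$\mathsf w_N(y_N)$ converges to the corresponding term for $\mathsf w_a(y)$. The
tails of the series are uniformly geometric. This proves the first claim. The second
one follows by passing to the limit in the second equation of \eqref{peierls}.
\qed

\section{The interpolating process}\label{sec4}

We now compare the random crystal with the effective medium. Our goal in this section
is the following estimate.

\begin{prop}\label{local}
There exists $a_0$ such that the following holds for each $a\ge a_0$, all large $N$
and all $s\in I$. With a probability at least $1-N^{-10}$, the matrix $G=G(z)$
satisfies
\[
\max_{x,x'}|G_{xx'}-M_{xx'}|\le\om^{2\delta}\rho,\qquad
\max_x\big|(G\beta G^*)_{xx}-f^\beta(x)\big|\le\om^\delta\rho,
\]
for each of the three sources in \eqref{sources}.
\end{prop}

\subsection{Uncovering the masses}

Let $t_w$, $w\in\Lambda$, be independent $\exp(1)$ variables, independent of the
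masses. At the time $t$, the sites in $U_t=\{w:t_w>t\}$ are still covered. We use
the filtration generated by the pairs $(t_w,\xi_w)$ with $t_w\le t$, and define
\[
G_t=(-\Delta-z^2-V_t-i\ga z\Pi)^{-1},\qquad
V_t(w)=\begin{cases}\la M_{ww},&w\in U_t,\\ z^2\xi_w,&w\notin U_t.\end{cases}
\]
Let $t_*=20\log N$. Outside an event of probability $N^{d-20}$, the set $U_{t_*}$ is
empty and $G_{t_*}=G$. The matrices $G_t$ are complex symmetric, and
\begin{equation}\label{ward}
\frac{G_t-G_t^*}{2i}=G_tY_tG_t^*=G_t^*Y_tG_t,\qquad
Y_t:=\im(z^2+V_t)+\ga\om\Pi\ge m_-\eta+\ga\om\Pi .
\end{equation}
In particular, $\|G_t\|\le C/\eta$.

Given a source $\beta$ and $f=f^\beta$, we add an auxiliary source at each covered
site, and set
\[
\beta_t=\beta+\la f1_{U_t},\qquad X_t=G_t\beta_tG_t^* .
\]
Since $\la f\lesssim\eta$, we have $\beta_t\lesssim Y_t$.

When the site $w$ is uncovered, $G_t$ jumps by $\tau\,G_te_we_w^TG_t$, where $G_t$
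stands for the value before the jump, and
\begin{equation}\label{tau}
\tau=\frac{v}{1-v\,G_t(w,w)},\qquad v=z^2\xi_w-\la M_{ww}.
\end{equation}
This happens at the rate one for each $w\in U_t$, with $\xi_w$ independent of the
past.

Next, we define a stopping time. Let
\[
\varrho(t)=e^{-t}+\om^{1/4},\qquad
b(t)=\rho\,\om^{4\delta}\exp\Big(\delta\log\frac1\om\int_0^t\varrho(t')dt'\Big).
\]
As $\int_0^{t_*}\varrho\le2$, we have $\om^{4\delta}\rho\le b(t)\le\om^{2\delta}\rho$
on $[0,t_*]$. The point of this choice is that
\begin{equation}\label{barrier}
\int_0^t\varrho\,b^l\,dt'\le\frac{C\,b(t)^l}{\log N},\qquad l=1,2 .
\end{equation}
We partition $\Lambda$ into boxes $\mathcal B$ with sides between $\om^{-1/2}$ and
$3\om^{-1/2}$. Let $\fs$ be the smaller of $t_*$ and the first time when one of the
following conditions fails:
\begin{itemize}
\item[(a)] $|G_t(x,x')-M_{xx'}|\le b(t)$ for all $x,x'$;
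\item[(b)] $\la\|G_te_x\|^2\le4C_0/a$ for all $x$;
\item[(c)] $|U_t\cap\mathcal B|\le\varrho(t)|\mathcal B|$ for all boxes $\mathcal B$.
\end{itemize}
By the Dvoretzky--Kiefer--Wolfowitz inequality, (c) holds for all $t$, outside an
event of probability at most $2N^d\exp(-2\om^{-1/2})$.

\begin{lemma}\label{before}
For $t<\fs$ and $x\in\Lambda$, we have
\begin{equation}\label{sparse}
\la\sum_{w\in U_t}\big(|G_t(x,w)|^2+|M_{xw}|^2\big)\le\frac{C\varrho(t)}a .
\end{equation}
In addition, for $w\in U_t$, the variable \eqref{tau} and its averages over $\xi_w$
satisfy
\begin{equation}\label{taumom}
|\tau|\le C\om^2,\qquad |\bbE_w\tau|\le2\la b(t),\qquad
\big|\bbE_w|\tau|^2-\la\big|\lesssim\la\om^2 .
\end{equation}
\end{lemma}
\proof
On each box, we compare a vector $u$ with its mean. Condition (c) and the Poincar\'e
inequality give
\[
\sum_{w\in U_t}|u_w|^2\le2\varrho(t)\|u\|^2+C\om^{-1}(u,-\Delta u).
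\]
For $u=G_te_x$ or $u=Me_x$, we have $(u,-\Delta u)\le C\log N+C\om^2\|u\|^2$, as in
\eqref{grad}. Now, \eqref{sparse} follows from (b), \eqref{M1} and
$\varrho\ge\om^{1/4}$.

Since $|v|\le C\om^2$ and $|G_t(w,w)|\le C\log N$, we may expand \eqref{tau}:
\[
\bbE_w\tau=\la\big(G_t(w,w)-M_{ww}\big)+O(\om^6\log^2N).
\]
Here, we have used $\bbE_wv=-\la M_{ww}$ and $\bbE_wv^2=\la+O(\om^6)$. As $d\le3$, we
have $\om^2\le C\om\rho$, so the error is $o(\la b)$. The other bounds in
\eqref{taumom} are immediate.
\qed

\subsection{The initial values}

The resolvent identity gives $G_0e_x=Me_x+G_0\chi$, where
$\chi_w=\la(M_{ww}-h_0)M_{wx}$. By \eqref{M2}, we have
$\|\chi\|^2\le\la\om^{10\delta}\rho^2$. Hence, $\la\|G_0\chi\|^2\le C\om^{10\delta}$,
and
\begin{equation}\label{init1}
\la\|G_0e_x\|^2\le\frac{2C_0}a,\qquad
|G_0(x',x)-M_{x'x}|\le\|G_0e_{x'}\|\,\|\chi\|\le C\om^{5\delta}\rho .
\end{equation}
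Equation \eqref{feq} says that $\|\beta_0^{1/2}Me_x\|^2=f(x)$. By \eqref{ward},
\[
\|\beta_0^{1/2}G_0\chi\|^2\lesssim\|G_0\|\,\|\chi\|^2\le C\om^{10\delta}\rho .
\]
Since $X_0(x,x)=\|\beta_0^{1/2}G_0e_x\|^2$, we obtain
\begin{equation}\label{init2}
|X_0(x,x)-f(x)|\lesssim\om^{5\delta}\rho .
\end{equation}

\subsection{The fluctuations of the Green's function}

We decompose $G_{t\wedge\fs}(x,x')$ into its initial value, a drift and a martingale
$\mathcal M_t$. For $t<\fs$, Lemma \ref{before} bounds the rate of the drift by
\[
2\la b\sum_{w\in U_t}|G_t(x,w)||G_t(w,x')|\le\frac{C\varrho b}a .
\]
By \eqref{barrier}, the drift up to the time $t$ is at most $Cb(t)/\log N$. Next,
condition (a) gives
\[
|G_t(x,w)G_t(w,x')|\le|M_{xw}M_{wx'}|+b\,|G_t(w,x')|+b\,|M_{xw}| .
\]
Using \eqref{M2} and \eqref{sparse}, we see that the predictable quadratic variation
grows at a rate at most
\[
2\la\sum_{w\in U_t}|G_t(x,w)G_t(w,x')|^2\le C\om^{10\delta}\rho^2+\frac{C\varrho b^2}a .
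\]
Thus, by \eqref{barrier}, its value at the time $t$ is at most
\[
\frac{C\,b(t)^2}{a\log N}.
\]
The jumps of $\mathcal M$ are at most $C\om^2\log^2N=o(b(0)/\log^2N)$.

We split $[0,t_*]$ into at most $C\log N$ intervals, on each of which $b$ at most
doubles. For each interval and each pair $x,x'$, we apply \eqref{freedman} to the
real and imaginary parts of $\mathcal M$. It follows that $|\mathcal M_t|\le b(t)/4$
for all $t\le t_*$ and all $x,x'$, outside an event of probability at most
$CN^{2d-ca}\log N$. This is less than $N^{-11}$ if $a_0$ is large. In view of
\eqref{init1}, outside this event we have
\begin{equation}\label{impa}
\max_{x,x'}|G_t(x,x')-M_{xx'}|\le b(t)/2,\qquad 0\le t\le\fs .
\end{equation}

\subsection{The fluctuations of the energy density}

Let $t<\fs$. The matrix $X_t$ is non-negative. By \eqref{ward}, (a) and \eqref{M1},
we have $X_t(x,x)\lesssim\rho$ and $\|X_t\|\lesssim1/\eta$. Therefore,
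\begin{equation}\label{Xb}
|X_t(w,x)|\lesssim\rho,\qquad
\la\sum_w|X_t(w,x)|^2\le\la\|X_t\|X_t(x,x)\lesssim1 .
\end{equation}
When $w$ is uncovered, the row $x$ of $G_t$ changes by $\tau G_t(x,w)$ times the row
$w$, and the auxiliary source at $w$ is removed. Hence, $X_t(x,x)$ jumps by
\begin{equation}\label{jump}
2\re\big[\tau G_t(x,w)X_t(w,x)\big]
+|G_t(x,w)|^2\Big(|\tau|^2X_t(w,w)-\la f(w)\,|1+\tau G_t(w,w)|^2\Big).
\end{equation}
We average over $\xi_w$ and sum over $w\in U_t$. By \eqref{taumom}, (b) and
\eqref{Xb}, the first term contributes $\lesssim b$. The rate of the drift of
$X_t(x,x)$ is thus
\begin{equation}\label{Xdrift}
\la\sum_{w\in U_t}|G_t(x,w)|^2\big(X_t(w,w)-f(w)\big)+\mathcal R_t(x),\qquad
|\mathcal R_t(x)|\lesssim\om^{2\delta}\rho .
\end{equation}

The jumps \eqref{jump} are $\lesssim\om^2\rho$. To estimate the quadratic variation,
we use the inequality $|G_t(x,w)|^2\le2|M_{xw}|^2+2b^2$. Together with \eqref{M2}
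and \eqref{Xb}, it gives
\begin{align*}
\la\sum_w|G_t(x,w)X_t(w,x)|^2
&\le2\Big(\la\sum_w|M_{xw}|^4\Big)^{1/2}\Big(\la\sum_w|X_t(w,x)|^4\Big)^{1/2}\\
&\quad+2b^2\la\sum_w|X_t(w,x)|^2\lesssim\om^{4\delta}\rho^2 .
\end{align*}
The second term in \eqref{jump} adds
$\lesssim\la^2\rho^2\sum_w|G_t(x,w)|^4\lesssim\om^4\rho^2$ to the rate. By
\eqref{freedman}, the martingale part of $X_{t\wedge\fs}(x,x)$ stays below
$\om^{3\delta/2}\rho$, for all $x$ and all three sources, outside an event of
probability at most $N^{-11}$.

On the remaining event, let $Z(t)=\max_x|X_t(x,x)-f(x)|$. By \eqref{init2},
\eqref{Xdrift} and \eqref{sparse}, we have
\[
Z(t)\le2\om^{3\delta/2}\rho+\frac Ca\int_0^t\varrho(t')Z(t')dt',\qquad t\le\fs .
\]
The Gronwall inequality now gives
\begin{equation}\label{impX}
Z(t)\le\om^\delta\rho,\qquad 0\le t\le\fs .
\end{equation}

\medskip
\noindent{\bf The end of the proof of Proposition \ref{local}.}
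For the source $\beta\equiv\eta$, we have $\eta\|G_te_x\|^2\le X_t(x,x)$. Hence,
\eqref{feta} and \eqref{impX} imply that $\la\|G_te_x\|^2\le3C_0/a$ for $t\le\fs$.
Together with \eqref{impa}, this shows that (a) and (b) hold at the time $\fs$ with
strict inequalities. As $G_t$ is right-continuous, we must have $\fs=t_*$, outside the
exceptional events above. Their total probability is less than $N^{-10}$. At the
time $t_*$, we have $G_t=G$ and $\beta_t=\beta$, so that \eqref{impa} and
\eqref{impX} are the required estimates.
\qed

\section{The proof of convergence in Theorem \ref{main}}

It suffices to consider the test functions supported in a fixed interval $I$.

\subsection{Convergence with a large damping}

Fix a rational $a\ge a_0$, and apply Proposition \ref{local} on a grid of frequencies
with the spacing $N^{-5}$. By the Borel--Cantelli lemma, its conclusion holds almost
surely at all grid points, for all large $N$. Since $\|G\|\le C/\eta\le CN^{4/3}$,
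passing to the nearest grid point changes the entries of $G$ and $G\beta G^*$ by
$O(1/N)=o(\rho)$. We now fix a realization of the masses for which this holds for
all rational $a\ge a_0$. The rest of the proof is deterministic.

Let $s_N\to s$ in $I$, put $\om=\eps s_N$, and let $x^N$ be as in the theorem. Note
that $\phi_j(x,z)=|z|^2\om^{-1}(G\beta G^*)_{xx}$ for $\beta=\ga\om\Pi_j$.
Propositions \ref{Mest}, \ref{flim} and \ref{local} show that, for $z=\om+ia/N$ and
rational $a\ge a_0$,
\begin{gather}
\frac{\im H_{x^Nx^N}(z)}{\om\rho}\to1,\qquad
\frac{\im\tr H(z)}{\om\rho N^d}\to1,\qquad
\max_x|G_{xx}(z)|=O(\log N),\label{L1}\\
\frac{\phi_0(x^N,z)}{\om\rho}\to\mathsf w_a(y),\qquad
\frac{\phi_1(x^N,z)}{\om\rho}\to\mathsf w_a(1-y),\qquad
\frac{\cT_N(z)}{4\om\rho N^{d-1}}\to\mathsf j_a .\label{L2}
\end{gather}
In the second limit in \eqref{L1}, the sites that are not interior are negligible,
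by \eqref{M1}.

\subsection{Analytic continuation in the damping}

\begin{lemma}\label{alla}
The statements \eqref{L1} and \eqref{L2} hold for every $a>0$. Moreover,
\begin{equation}\label{L3}
\limsup_{N\to+\infty}\frac{\cP\cT_N(z)-\cT_N(z)}{\om\rho N^{d-1}}\le Ca .
\end{equation}
\end{lemma}
\proof
Let $a$ vary in the complex half-plane $\re a>0$, so that $z=z(a)$ covers the upper
half-plane. The first two expressions in \eqref{L1} are positive harmonic functions
of $a$, bounded at one point. By the Harnack inequality, they form normal families.
Any limit point is real analytic on $(0,+\infty)$ and equals $1$ for $a\ge a_0$,
hence for all $a>0$. The third statement in \eqref{L1} extends to all $a>0$ by the
Borel--Carath\'eodory inequality
\[
|H_{xx}(z(a))-H_{xx}(z(a_1))|\le C(a,a_1)\im H_{xx}(z(a_1)),
\]
with a rational $a_1\ge a_0$. Now, \eqref{L3} follows from \eqref{sand2} and
\eqref{L1}, since $N\om\rho\asymp\om^{-2}$.

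To extend \eqref{L2}, consider the holomorphic function
\[
\Phi_j(x,a)=\ga\sum_{w\in\Gamma_j}H_{wx}(z(a))\,\overline{H_{wx}(z(\bar a))}.
\]
It equals $\phi_j(x,z(a))$ for real $a$, and
$|\Phi_j(x,a)|^2\le\phi_j(x,z(a))\,\phi_j(x,z(\bar a))$. As $\phi_j\le\im H_{xx}$,
the functions $\Phi_j(x^N,\cdot)/(\om\rho)$ are locally bounded, uniformly in $N$.
The same is true for $\sum_{x\in\Gamma_1}\Phi_0(x,\cdot)/(\om\rho N^{d-1})$. Indeed,
$\cT_N\le\cP\cT_N$, and the positive harmonic function
$\cP\cT_N/(\om\rho N^{d-1})$ is bounded at $a_1$, by \eqref{L2} and \eqref{L3}. The
limits in \eqref{L2} are holomorphic in $a$, so the Vitali theorem finishes the
proof.
\qed

\subsection{Removal of the damping}

By Lemma \ref{alla} and \eqref{sand1}, we have, for each $a>0$,
\begin{equation}\label{L4}
\begin{aligned}
&\limsup_{N\to+\infty}\Big|\frac{\cP\cT_N(z)}{4\om\rho N^{d-1}}-\mathsf j_a\Big|\le Ca,\\
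&\limsup_{N\to+\infty}\Big|\frac{\cP\phi_0(x^N,z)}{\om\rho}-\mathsf w_a(y)\Big|
\le1-\mathsf w_a(y)-\mathsf w_a(1-y),
\end{aligned}
\end{equation}
and similarly for $\phi_1$. This holds along every convergent sequence $s_N$. In
particular, the ratios in \eqref{L4} are bounded uniformly in $s\in I$ for large
$N$, and we may integrate these bounds in $s$.

Let $P_u$ be the Poisson kernel at the height $u$, and let $F$ stand for
$\phi_j(x^N,\cdot)$ or for $N^{1-d}\cT_N$. We have
\[
\int\varphi(s)\,\cP F(\eps s+ia/N)\,ds=\int(P_u*\varphi)(s)F(\eps s)\,ds,\qquad
u=\frac a{\eps N}=a\eps^d .
\]
The Fourier transform shows that $\|P_u*\varphi-\varphi\|_\infty\le C_\varphi u$,
while \eqref{sumrule} gives $\int F(\eps s)ds\le C/\eps$. Therefore,
\[
\eps^{1-d}\Big|\int\varphi(s)\big[\cP F(\eps s+ia/N)-F(\eps s)\big]ds\Big|\le C_\varphi a .
\]
We combine this with \eqref{L4}, and let $N\to+\infty$ and then $a\to0$. By
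\eqref{azero} and dominated convergence, the right sides of \eqref{L4} disappear in
the limit. Since $\om\rho=c_d\eps^{d-1}s^{d-1}$, we obtain
\begin{align*}
\eps^{1-d}\int\varphi(s)\phi_0(x^N,\eps s)\,ds&\to
c_d\int\varphi(s)\,\mathsf w_0(y)\,s^{d-1}ds,\\
(\eps N)^{1-d}\int\varphi(s)\cT_N(\eps s)\,ds&\to
4c_d\int\varphi(s)\,j(s)\,s^{d-1}ds .
\end{align*}
The first limit also holds for $\phi_1$, with $\mathsf w_0(1-y)$ in place of
$\mathsf w_0(y)$. In view of \eqref{ET}, \eqref{azero} and $c_d=\pi C_d/2$, these are
\eqref{convE} and \eqref{convT}.
\qed

\section{Proof of Theorem \ref{fourier}}

Since $N=\eps^{-d-1}$, formula \eqref{landauer} can be written as
\[
\frac{\kappa_N}{N^{1/(d+1)}}=\frac1{2\pi\eps^dN^{d-1}}\int_0^\infty\cT_N(\om)\,d\om .
\]
As $\cT_N\ge0$, we may approximate the indicator function of $[1/A,A]$ from above and
from below in \eqref{convT}. It follows that, almost surely,
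\[
\liminf_{N\to+\infty}\frac{\kappa_N}{N^{1/(d+1)}}\ge
\lim_{N\to+\infty}\frac{\kappa_N^A}{N^{1/(d+1)}}=C_d\int_{1/A}^Aj(s)s^{d-1}ds .
\]
We now let $A\to+\infty$. It remains to check that $0<\kappa_*<+\infty$. By
\eqref{peierls}, we have $j(s)\ge\mathsf b>0$. Next, take $T_0=1$ and $T_1=0$, so
that $0\le W\le1$. Multiplying \eqref{kin} by $\mu$ and integrating, we get
\[
R(s)j(s)=\langle\mu^2W(s,0,\cdot)\rangle-\langle\mu^2W(s,1,\cdot)\rangle\le1 .
\]
Thus, $j(s)\le\min(1,1/R(s))$, and the integral in \eqref{kstar} converges.
\qed

\appendix
\section{Proof of Lemma \ref{osc}}\label{app}

Suppose that $\om^{1/32}\le\vt<1$. For a propagating mode, let $q_0>0$ be the real
wave number obtained by replacing $E$ with $\re E$, so that
$c\vt\om\le q_0\le C\om$. When the other components of $k$ are fixed, the
propagating modes form an interval in $k_2$, with at most $C\om N$ lattice points.
Denoting by a prime the derivative in $k_2$, we have
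\[
q'=-\frac{\sin k_2}{\sin q},\qquad
q_0''=-\frac{\cos k_2+(q_0')^2\cos q_0}{\sin q_0},\qquad
\frac c\om\le|q_0''|\le\frac C{\vt^3\om}.
\]
We apply \eqref{vdc} in the integer variable $Nk_2/(2\pi)$, with
$\varkappa=c|\ell|/(\om N^2)$ and $A=C\vt^{-3}$, and sum by parts. Let $\Psi$ be an
amplitude whose supremum and total variation in $k_2$ are at most $\|\Psi\|_*$ on
each such interval. Then,
\begin{equation}\label{A1}
\Big|\cA\big[1_{\rm prop}\Psi e^{i(\ell q_0+k\cdot\mathbf x)}\big]\Big|
\le C\om^{d-1}\|\Psi\|_*\Big(\vt^{-3}\Big(\frac{|\ell|}{\om N^2}\Big)^{1/2}
+\frac1{(\om|\ell|)^{1/2}}\Big).
\end{equation}
On the propagating modes, we have
\[
|q'|\le\frac C\vt,\qquad |r'|\le\frac C{\vt\om},\qquad
\Big|\Big(\frac1{\sin q}\Big)'\Big|\le\frac C{\vt^3\om^2},\qquad
|(q-q_0)'|\le\frac{C\eta}{\vt^3\om^2}\le\frac{Ca}{\vt^3\om N}.
\]

To prove \eqref{osc2}, we take
$\Psi=\psi(\mu)e^{i\ell(q-q_0)}\overline{e^{i\ell'(q-q_0)}}$. For fixed $\vt$ and
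$a$, the quantity $\|\Psi\|_*$ is bounded. It remains to use \eqref{A1}, with
$\ell-\ell'$ in place of $\ell$, and to recall that $\om N\to+\infty$.

To prove \eqref{osc1}, we take $\vt=\om^{1/32}$ and
$\Psi=r^\nu e^{i\ell(q-q_0)}/\sin q$. By \eqref{imq} and the above bounds,
\[
\|\Psi\|_*\le C^{\nu+1}\vt^{-4}\om^{-1}e^{-ca\ell/N}.
\]
Since $\om N\ge c\om^{-2}$ and $\ell\ge\om^{-3/2}$, the last factor in \eqref{A1} is
at most $C\om^{1/4}(1+\ell/N)$. Thus, the propagating modes contribute at most
$C^{\nu+1}\om^{1/8}\rho\,e^{-ca\ell/N}$. By \eqref{imq} and \eqref{count}, the
grazing modes contribute at most $C^{\nu+1}\vt\rho\,e^{-ca\ell/N}$. Finally, for the
evanescent modes we have $\ell\im q\ge c\om^{-1/4}+ca\ell/N$, so their contribution
is negligible.
\qed

\end{document}
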